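# Testing total unimodularity in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm with one-sided error that decides whether an $m\times n$ matrix is totally unimodular in time $O(mn\log^5(m+n))$. The best previous bound, due to Truemper (1990), is $O((m+n)^3)$. The main step decomposes a binary matroid along its 3-separations in near-linear time. It applies breadth-first search to cuts of rank two, as the split decomposition algorithm of Charbit, de Montgolfier and Raffinot does to cuts of rank one.

## 1. Introduction

A matrix is *totally unimodular* (TU) if every square submatrix has determinant $0$ or $\pm1$. These matrices are a basic source of integral polyhedra [Sch86].

**Previous results.** Seymour's decomposition theorem for regular matroids [Sey80] gave the first polynomial-time test for total unimodularity. Truemper [Tru90] reduced the running time to $O((m+n)^3)$; see also [WT13, DK12]. To our knowledge, no subcubic algorithm, deterministic or randomized, was known. Faster algorithms were known in special cases:

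- graphic matroids can be recognized in almost linear time [Fuj80, BW88];
- series-parallel matrices can be recognized in expected linear time [Wal21];
- for matroids of bounded branch-width over a fixed finite field, given in standard form, monadic second-order properties can be tested in quadratic time [CKO26].

**New result.** We work on a word RAM with $O(\log(m+n))$-bit words.

**Theorem 1.** *For every constant $c$ there is a randomized algorithm that, given an $m\times n$ matrix $A$, runs in time $O(mn\log^5(m+n))$. If $A$ is not TU, it always rejects. If $A$ is TU, it accepts with probability at least $1-(m+n)^{-c}$.*

For square matrices this lowers the exponent from $3$ to $2$. For matrices given as arrays it is optimal up to the logarithmic factor. Indeed, for $m,n\ge2$, distinguishing the all-ones matrix from one with a single entry changed to $-1$ requires $\Omega(mn)$ probes.

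Theorem 1 follows from a decomposition algorithm for arbitrary 3-connected binary matroids (Theorem 5), which is also new.

**Method and credits.** Charbit, de Montgolfier and Raffinot [CMR12] compute the splits of a graph, that is, its cuts of rank one. Their idea is that a breadth-first search (BFS) turns the rank condition into a set-theoretic one. Within a BFS layer, the borders of splits are the modules that overlap no member of a family of neighbourhoods and complements of neighbourhoods. This family is too large to write down, so it is handled through a small surrogate.

The 3-separations of a binary matroid are cuts of rank two in a bipartite graph, and we also use BFS for them. One BFS lowers the rank of every relevant cut by one (Lemma 6). A second BFS turns the remaining rank condition into containment conditions on neighbourhoods and their symmetric differences (Lemma 7, our analogue of Theorem 4 of [CMR12]). We handle these sets through linear fingerprints. BFS layers also give a fast sign test (Lemma 2), and the algorithm of [CMR12] itself handles the 2-separations.

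We use several other known ideas.

- Lemma 6 is a form of the augmentation step of matroid intersection.
- Growing a separation by forced implications goes back to [Sey80, Tru90].
- Stopping a search early and choosing a random visited vertex as a sink is due to Forster et al. [FNSYY20].
- Linear sketches are used to find edges leaving a set in [AGM12], and to find repeated rows in [Wal21].

## 2. Preliminaries

Let $B$ be a binary matrix with row set $R$ and column set $C$, and let $V=R\cup C$. The matroid $M=M(B)$ on $V$ is represented over $\mathbb F_2$ by $[I\mid B]$. We identify elements with their vectors in $\mathbb F_2^R$, so rows are unit vectors. We write $\langle X\rangle$ for the span of $X$ and $\operatorname{rk}X$ for its dimension, and put $X_R=X\cap R$ and $X_C=X\cap C$.

Let $G$ be the bipartite graph on $V$ with biadjacency matrix $B$. Let $\Gamma$ be its adjacency matrix, and let $a_v\in\mathbb F_2^V$ be row $v$ of $\Gamma$. The unit vectors of $\mathbb F_2^V$ are denoted $e_v$.

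For a partition $(X,Y)$ of $V$, put $\lambda(X)=\dim(\langle X\rangle\cap\langle Y\rangle)$. This function is symmetric and submodular. Let $E_1$ and $E_2$ be the column spaces of $B[X_R,Y_C]$ and $B[Y_R,X_C]$. Then

$$\langle X\rangle=\mathbb F_2^{X_R}\oplus E_2,\qquad \langle Y\rangle=E_1\oplus\mathbb F_2^{Y_R},\qquad \langle X\rangle\cap\langle Y\rangle=E_1\oplus E_2. \tag{1}$$

Hence $\lambda(X)=\operatorname{rank}\Gamma[X,Y]$, and

$$\operatorname{rk}X-\lambda(X)=\operatorname{rk}V-\operatorname{rk}Y=|X_R|-\operatorname{rank}B[X_R,Y_C]. \tag{2}$$

If $G$ is connected, its *splits* are the partitions with $\lambda(X)=1$.

We call $M$ *3-connected* if $|V|\ge4$ and $\lambda(X)\ge\min(2,|X|,|Y|)$ for all partitions. In that case:

- the rows of $B$ are distinct and each has at least two ones, and the same holds for the columns;
- the elements are distinct nonzero vectors, so any four of them have rank at least 3.

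We use the following published results.

**(F1)** [Cun82, Dah00, CMR12] Given a connected graph, one can compute in linear time a tree whose leaves are its vertices and whose edges induce splits. The quotient graph at each internal node is a clique, is a star, or has no split with two or more vertices in each part. (The quotient has one vertex for each branch at the node, and two branches are adjacent if an edge joins them.)

**(F2)** [Oxl11] $M(B)$ is regular if and only if the ones of $B$ can be signed to give a TU matrix. Regularity is preserved by minors, parallel extensions, 1-, 2- and 3-sums, and $\Delta$–$Y$ and $Y$–$\Delta$ exchanges. The parts of a 1- or 2-sum are isomorphic to minors of it.

**(F3)** [Sey80; Oxl11, §9.3] Let $M$ be binary and 3-connected, with $\lambda(X)=2$ and $|X|,|Y|\ge4$. Extend each of $X$ and $Y$ by three new elements, represented by the nonzero vectors of $\langle X\rangle\cap\langle Y\rangle$. Then $M$ is the 3-sum of the two resulting matroids, and both are isomorphic to minors of $M$.

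**(F4)** [Sey80; Oxl11, Ch. 13] A 3-connected binary matroid with no partition as in (F3) is regular if and only if it is graphic, cographic or isomorphic to the ten-element matroid $R_{10}$.

**(F5)** [Fuj80, BW88] Whether $M(B)$ is graphic can be decided in time linear in the size of $B$, up to an inverse Ackermann factor. Transposing $B$ tests whether it is cographic.

Throughout, $\nu$ is an upper bound on the number of elements, and $\Lambda=\log_2\nu$. For Theorem 1 we take $\nu=m+n$. "With high probability" (whp) means with probability at least $1-\nu^{-c}$, where $c$ can be made arbitrarily large by increasing hidden constants. We take union bounds over polynomially many such events without comment.

## 3. Reduction to 3-connected binary matroids

We may assume that $A$ has entries in $\{0,\pm1\}$ and, by transposing, that $m\le n$. Let $B$ be the support of $A$.

**Lemma 2.** *There is a deterministic $O(mn)$-time test such that $A$ is TU if and only if $A$ passes the test and $M(B)$ is regular.*

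*Proof.* We give a fast version of Camion's sign test [Cam65]. Give each edge of $G$ its entry in $A$ as a weight. In a TU matrix every induced cycle has weight $0 \pmod 4$, since otherwise its submatrix has determinant $\pm2$.

Treat the components of $G$ separately. Run a BFS, and let $\pi(v)$ be the parent of $v$. Every edge joins consecutive layers. For distinct $x,y$ in a common layer $h$, define a path $\Pi(x,y)$ by the first applicable rule:

- if $\pi(x)$ is adjacent to $y$, take $x,\pi(x),y$;
- if $\pi(y)$ is adjacent to $x$, take $x,\pi(y),y$;
- otherwise take $x,\Pi(\pi(x),\pi(y)),y$.

By induction, this is an induced path whose interior lies in layers before $h$.

Tabulate the weight of $\Pi(x,y)$ modulo 4 for all such pairs of *rows*, in order of increasing layer. Each entry needs at most two steps of the recursion, so this takes $O(m^2)$ time. The weight for a pair of columns is then available in constant time.

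Let $vy$ be a non-tree edge, with $y$ in layer $h$ and $v$ in layer $h+1$. Then $v$ and $\Pi(\pi(v),y)$ form an induced cycle. The test checks that all these cycles have weight $0\pmod4$. It takes $O(mn)$ time. Every TU matrix passes it and has regular support.

The cycle of $vy$ contains no other non-tree edge that reaches layer $h+1$ or beyond. So these cycles are independent and form a basis of the cycle space.

Suppose $A$ passes and $B$ has a TU signing $A'$. Changing one sign changes the weight of a cycle through that edge by $2\pmod 4$. So the set of edges on which $A$ and $A'$ differ meets every basis cycle evenly, and is therefore an edge cut. Thus $A$ arises from $A'$ by negating rows and columns, and $A$ is TU. ∎

**Lemma 3.** *In $O(mn)$ time one can compute matrices of 3-connected binary matroids $M_i$ such that $M(B)$ is regular if and only if every $M_i$ is. Their ranks sum to at most $2m$, and each has at most $m+n$ elements.*

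*Proof.* Components of $G$ correspond to 1-sums, so assume $G$ is connected. Let $(X,Y)$ be a split with $|X|,|Y|\ge2$, and let $xy$ be an edge with $x\in X$ and $y\in Y$. By (1), $M$ is the 2-sum of the matroids of $G[X\cup\{y\}]$ and $G[Y\cup\{x\}]$. These two graphs together have one more row than $G$.

Decomposing in this way along the tree of (F1) produces the quotient graphs. They are bipartite, and their numbers of rows $m_i$ satisfy $\sum(m_i-1)=m-1$. Stars give regular matroids and can be discarded. The other quotients give 3-connected matroids, for which $m_i\le 2(m_i-1)$.

To construct the quotients, root the tree at a leaf and run a BFS of $G$ from that vertex. For each tree edge, let $x$ be the first discovered vertex of the part not containing the root. These vertices can be computed bottom-up, and the edge $x\pi(x)$ crosses the split. At a node, represent each branch by the end of its crossing edge that lies in the branch. The quotient is the subgraph induced by these representatives, and can be read from $B$. ∎

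## 4. Sides and torsos

From now on $M$ is binary and 3-connected.

A *side* is a set $X\subseteq V$ with $\lambda(X)\le2$ and $\operatorname{rk}X\ge3$. It is *proper* if $Y=V\setminus X$ also has rank at least 3. Proper sides are exactly the parts of vertical 3-separations.

For a proper side $X$ we have $\lambda(X)=2$. Its *triangle* $T$ is the set of the three nonzero vectors of $\langle X\rangle\cap\langle Y\rangle$. The *torsos* $M_X$ and $M_Y$ are the matroids of the vector sets $X\cup T$ and $Y\cup T$, without repeated vectors. Each has at most $|V|$ elements, and

$$(\operatorname{rk}M_X-2)+(\operatorname{rk}M_Y-2)=\operatorname{rk}M-2. \tag{3}$$

**Lemma 4.** *Let $X$ be a proper side.*

1. *Every $Z\subseteq Y\setminus T$ has the same rank and the same value of $\lambda$ in $M$ and in $M_Y$.*
2. *Both torsos are 3-connected.*
3. *$M$ is regular if and only if both torsos are.*

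*Proof.* Let $(U,W)$ be a partition of $Y\cup T$ with $T\subseteq\langle W\rangle$, and put $H=\langle W\rangle+\langle X\rangle$. Then

$$\langle U\rangle\cap H=\langle U\rangle\cap\langle W\rangle. \tag{4}$$

Indeed, suppose $u=w+x$ with $u\in\langle U\rangle$, $w\in\langle W\rangle$ and $x\in\langle X\rangle$. Then $x\in\langle X\rangle\cap\langle Y\rangle\subseteq\langle W\rangle$.

For part 1, take $U=Z$ and note that $H=\langle V\setminus Z\rangle$.

For part 2, $M_Y$ has rank at least 3 and contains $T$, so it has at least four elements. Suppose $(U,W)$ violates its 3-connectivity. Then $\dim(\langle U\rangle\cap\langle W\rangle)$ is at most 1 and, as the vectors are distinct and nonzero, it is less than both $\operatorname{rk}U$ and $\operatorname{rk}W$. By symmetry assume $|W\cap T|\ge2$, so that (4) applies.

The set $U'=U\setminus\langle W\rangle$ is a nonempty subset of $Y$. It is disjoint from $H$ by (4), whereas $V\setminus U'\subseteq H$. Hence $\lambda(U')\le1$ in $M$, which forces $|U'|=1$. But then $\lambda(U')=0$, a contradiction. The same argument applies to $M_X$.

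Part 3 follows from (F2) and (F3) if $|X|,|Y|\ge4$. Otherwise, say $|X|=3$. By (2), $\langle Y\rangle$ is a hyperplane. Cocircuits of $M$ have at least three elements, so $X$ is an independent triad and $T$ consists of its pairwise sums. Thus $M_X\cong M(K_4)$ and, up to parallel elements, $M_Y$ is obtained from $M$ by a $Y$–$\Delta$ exchange. Apply (F2). ∎

**Theorem 5.** *Let $M(B)$ be 3-connected, with rank $r$ and $N\le\nu$ elements. There is a randomized $O(rN\Lambda^5)$-time algorithm that either aborts or outputs matrices of matroids obtained from $M(B)$ by repeatedly replacing a matroid by its two torsos. Whp it does not abort and no output matroid has a proper side.*

*Proof of Theorem 1 from Theorem 5.* Apply Lemmas 2 and 3, and then apply Theorem 5 to each $M_i$. Accept if the sign test passes, no run aborts, and every output matroid is graphic, cographic or $R_{10}$.

By (3), the ranks of the output matroids sum to $O(m)$. Each has at most $m+n\le 2n$ elements. So, using (F5), the total time is $O(mn\Lambda^5)$.

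If we accept, then $A$ is TU by Lemmas 2–4. If $A$ is TU, all output matroids are regular, and whp none has a proper side. A partition as in (F3) would give a proper side, so we accept by (F4). ∎

The rest of the paper proves Theorem 5.

## 5. Two breadth-first searches describe a side

### Lowering the rank

Let $P=v_0v_1\dots v_\ell$, with $\ell\ge1$, be a shortest path between its ends in $G$. The vertex $v_i$ lies in BFS layer $i$ from $v_0$. So $P$ is induced and, as $G$ is bipartite, *every vertex has at most two neighbours on $P$*.

For $z\in\mathbb F_2^V$, let $z^\circ$ be $z$ with its coordinates on $P$ set to zero. Put $I_j=\{v_{j-1},v_{j-3},\dots\}$, with $I_0=\emptyset$. Define a $V\times V$ matrix $K$ by its rows:

$$K_{v_j}=\sum_{v\in I_j}(e_v+a_v^\circ),\qquad K_u=a_u^\circ+\sum_{j:\;uv_j\in E(G)}K_{v_j}\quad(u\notin P). \tag{5}$$

Column $v_\ell$ of $K$ is zero.

**Lemma 6.** *If $v_0\in X$ and $v_\ell\notin X$, then $\operatorname{rank}K[X,V\setminus X]=\lambda(X)-1$.*

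*Proof.* Since $P$ is induced, a telescoping sum gives

$$e_{v_j}\equiv\sum_{v\in I_j}(a_v+a_v^\circ)\pmod{e_{v_0}}. \tag{6}$$

So $e_{v_0}$, the vectors $a_{v_i}$ with $i<\ell$, and the vectors $e_u$ with $u\notin P$ together span $\mathbb F_2^V$. There are $|V|$ of them, so they form a basis. Define a linear map $\Phi$ by

$$\Phi(e_{v_0})=0,\qquad \Phi(a_{v_i})=e_{v_i}\ \ (i<\ell),\qquad \Phi(e_u)=e_u\ \ (u\notin P).$$

Its kernel is spanned by $e_{v_0}$. By (5) and (6), $\Phi(e_{v_j})=K_{v_j}$, and hence $\Phi(a_u)=K_u$ for $u\notin P$. Thus, for every $u\ne v_\ell$, the map $\Phi$ sends $\{e_u,a_u\}$ onto $\{e_u,K_u\}$.

The span of $\{e_u,a_u:u\in X\}$ has dimension $|X|+\lambda(X)$ and contains the kernel. Its image is the span of $\{e_u,K_u:u\in X\}$, which has dimension $|X|+\operatorname{rank}K[X,V\setminus X]$. ∎

### Rank one as a closure condition

View $K$ as a digraph, with an arc $u\to v$ when $K[u,v]=1$. Let $Q=w_0w_1\dots w_k$, with $k\ge1$, be a shortest directed path between its ends. Thus $K[w_i,w_j]=0$ for $j>i+1$.

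Call $F\subseteq V$ *closed* if the following hold for every $u\in F$.

- **(a)** If $K[u,w_j]=0$ for all $j\ge1$, then $\operatorname{supp}K_u\subseteq F$.
- **(b)** Otherwise, for the largest $j$ with $K[u,w_j]=1$, we have $w_{j-1}\in F$ and $\operatorname{supp}(K_u+K_{w_{j-1}})\subseteq F$.
- **(c)** If $u=w_j$ with $j\ge1$, then $w_{j-1}\in F$ and $\operatorname{supp}K_{w_{j-1}}\subseteq F$.

Every set has a unique smallest closed superset, its *closure*.

**Lemma 7.** *If $w_0\in F$ and $w_k\notin F$, then $F$ is closed if and only if $\operatorname{rank}K[F,V\setminus F]\le1$. Moreover, the closure of a set avoiding $v_\ell$ and $w_k$ also avoids them.*

*Proof.* Suppose the rank is at most 1. Two arcs of $Q$ leaving $F$ would give a nonsingular triangular $2\times2$ submatrix. So $F\cap Q=\{w_0,\dots,w_i\}$ for some $i<k$, and for every $u\in F$,

$$K_u=K[u,w_{i+1}]\cdot K_{w_i}\quad\text{on }V\setminus F. \tag{7}$$

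This gives (a) at once. It gives (c) because $K[w_{j-1},w_{i+1}]=0$ for $j\le i$.

In (b), equation (7) forces $j\le i+1$, so $w_{j-1}\in F$. The rows $K_u$ and $K_{w_{j-1}}$ agree at $w_{i+1}$: both entries are 1 if $j=i+1$, and both are 0 otherwise. By (7) the two rows agree outside $F$.

Conversely, suppose $F$ is closed. By (c), $F\cap Q=\{w_0,\dots,w_i\}$ for some $i$, and $K_{w_0},\dots,K_{w_{i-1}}$ vanish outside $F$. By (a) and (b), each $K_u$ with $u\in F$ agrees outside $F$ with $0$ or with $K_{w_i}$. So the rank is at most 1.

Finally, no rule adds $v_\ell$, since its column is zero and it is not on $Q$ unless it equals $w_0$. We always apply the lemma with $w_0\ne v_\ell$, and assume this in its last assertion. Rule (a) does not add $w_k$. From $Q$, rule (b) adds only vertices $w_i$ with $i<j$, and rule (c) adds only vertices $w_i$ with $i\le j$. So $w_k$ is never added. ∎

## 6. Finding and removing one side

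### The data structure

Suppose the current matroid has rank at most $r$ and at most $N$ elements. We store $B$ in an $r\times N$ array, with a fixed slot for each row and column.

Each slot receives an independent uniformly random label in $\mathbb F_2^{\kappa}$, where $\kappa=\Theta(\Lambda)$. The *fingerprint* of a binary vector indexed by slots is the sum of the labels of its support. This is a linear function of the vector.

For each element $v$ we keep a balanced binary tree over the slots of the opposite type. Each node stores the fingerprint of $a_v$ restricted to that node's interval. Construction takes $O(rN)$ time, and changing an entry takes $O(\Lambda)$ time.

We also keep a set $J\subseteq V$ of *masked* elements, normally empty. In the trees, though not in the array, every entry whose row and column are both masked is set to zero. Masking $O(p)$ rows and $O(q)$ columns one at a time, and unmasking them afterwards, costs $O(pq\Lambda)$ for $p,q\ge1$.

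The structure supports the following query.

> **Next$(L)$**, for a list $L$ of masked elements: return the first element of $\operatorname{supp}\big(\sum_{v\in L}a_v\big)\setminus J$, or report that there is none.

To answer it, treat the rows and the columns of $L$ separately. Descend their trees simultaneously, always entering the first child whose fingerprints have nonzero sum. This takes $O(|L|\Lambda)$ time.

We analyse the algorithm as though every tested nonzero vector had a nonzero fingerprint. This is valid despite adaptivity. The idealized execution, in which all tests are exact, does not depend on the labels. It tests $\nu^{O(1)}$ vectors, and each nonzero one has fingerprint zero with probability $2^{-\kappa}$. Hence whp the real and idealized executions coincide.

### Local search

A *seed* is a set of three or four elements of rank at least 3. A set is *$(p,q)$-bounded* if it has at most $p$ rows and at most $q$ elements.

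**Lemma 8.** *Let $S$ be a seed.*

1. *Let $4\le p\le q$ and $|R|\ge2p+2$. There is an $O(pq\Lambda)$-time procedure that either fails or returns a $(p,q)$-bounded side containing $S$. If such a side exists, it succeeds with probability at least $1/4$.*
2. *Given distinct $t,t'\notin S$, one can find in $O(rN\Lambda)$ time a side $F\supseteq S$ that is contained in every side that contains $S$ and avoids $t$ and $t'$.*

*Proof.* The procedure for part 1 has three stages.

*Stage 1.* Run a BFS from $S$ in $G$. Stop as soon as more than $2p$ rows or more than $2q$ elements have been discovered. This happens because $G$ is connected. In the first case choose $t$ uniformly among the discovered rows, and otherwise choose it uniformly among all discovered elements. Fail if $t\in S$. Let $P$ be the BFS path from $S$ to $t$. It defines $K$ by (5).

*Stage 2.* Do the same in the digraph $K$, obtaining $t'$ and a path $Q$ from $S$ to $t'$. This search also reaches its limit. Otherwise the set $F$ of reached vertices avoids $t$ and satisfies $K[F,V\setminus F]=0$. Then $\lambda(F)=1$ by Lemma 6, although $|F|\ge3$ and $|V\setminus F|\ge2$.

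*Stage 3.* Compute the closure $F$ of $S$ by applying (a)–(c) to each discovered element. Fail as soon as the set is not $(p,q)$-bounded. Otherwise return $F$.

*Correctness.* Both paths start in $S$, and $t,t'\notin S$. In particular $w_0\ne v_\ell$. By Lemma 7, a returned set $F$ avoids $t$ and $t'$ and has $\operatorname{rank}K[F,V\setminus F]\le1$. By Lemma 6, $\lambda(F)\le2$. So $F$ is a side.

Now let $X\supseteq S$ be a $(p,q)$-bounded side. Each of $t$ and $t'$ lies outside $X$ with conditional probability at least $1/2$. If both do, then $X$ is closed by Lemmas 6 and 7. Hence $F\subseteq X$ and the procedure succeeds.

*Running time.* Each stage discovers $O(p)$ rows and $O(q)$ elements. The path $P$ alternates between rows and columns, so $|P|=O(p)$. The matrix $K$ is never constructed. Formula (5) and the bound of two neighbours on $P$ give three facts.

- Once the neighbours of $u$ and $v$ on $P$ are known, $K[u,v]$ can be computed in constant time. Finding these neighbours costs $O(p)$ per discovered element.
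- Outside $P$, the row $K_u$ equals a sum of $O(p)$ explicitly known vectors $a_v$ with $v\in P\cup\{u\}$.
- If $u\notin P$, all these $v$ have the same type (row or column) as $u$. So an arc of $K$ between vertices outside $P$ joins a row and a column.

By the last fact, of any two consecutive vertices of $Q$, one is a row or lies on $P$. Hence $|Q|=O(p)$, and the index $j$ in (b) can be found in $O(p)$ time.

In each stage we mask the elements discovered in that stage. In Stages 2 and 3 we also mask $P$. Masking costs $O(pq\Lambda)$ in total.

To process an element, we must list the undiscovered elements in the supports of $O(1)$ vectors. These have the form $a_u$, $K_u$ or $K_u+K_w$, where $u$ and $w$ are already discovered; in (b) and (c) we add $w_{j-1}$ first. We check the coordinates on $P$ directly. We find the others by repeated calls to Next with a list of length $O(p)$.

Each call either discovers an element or finishes a vector. So there are $O(q)$ calls, each costing $O(p\Lambda)$. This proves part 1.

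For part 2, run the three stages without size limits, using the given $t$ and $t'$. The set reached in Stage 2 has $\lambda=1$, so it equals $V\setminus\{t\}$ and contains $t'$. The rest of the proof applies with $p=r$ and $q=N$. ∎

### Cutting off a side

To *cut off* a proper side $X$ means to output a matrix of $M_X$ and replace the current matroid by $M_Y$. We say that this *touches* the elements of $X\cup T$.

**Lemma 9.** *In time $O\big(((|X_R|+1)N+|X|r)\Lambda\big)$ one can check that a given set $X$ is a proper side and, if so, cut it off. The operation deletes $X$ and inserts at most three elements, of which at most two are rows. Untouched elements keep their type. A fingerprint error can make the operation abort, but cannot make it produce an incorrect matrix.*

*Proof.* Read $B[X_R,Y_C]$ and $B[Y_R,X_C]$. In time linear in their sizes, check that their ranks sum to 2 and find bases of $E_1$ and $E_2$. By (1), this gives $\operatorname{rk}X$, $\operatorname{rk}Y$ and $T$.

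By (1), $Y_R$ together with a basis of $E_1$ is a basis of $M_Y$, and the basis of $E_1$ lies in $T$. In the new basis, the $Y_R$-coordinates of each element of $Y$ are unchanged. Its remaining coordinates, at most two, can be read from $B[X_R,Y_C]$.

So it suffices to delete $X$, delete the columns of $Y$ that lie in $T$, and insert the missing elements of $T$ as rows or columns. This changes $O((|X_R|+1)N+|X|r)$ entries.

To find the columns that lie in $T$, compare their fingerprints with those of the three vectors of $T$. No true match is missed. Confirm each match directly, and abort if one is false.

The matrix of $M_X$ is written down in the same way, using direct comparisons. ∎

## 7. The decomposition algorithm

We describe one *round*, applied to a 3-connected matroid of rank $r\ge256$ with $N$ elements. The numbers $r$ and $N$ stay fixed during the round, while the current matroid shrinks as sides are cut off.

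**The round ends immediately if the current rank drops to $r/2$ or below.** So we may assume $|R|>r/2$ throughout.

The *weight* of a set $X$ is

$$\|X\|=\max\big(|X_R|/r,\ |X|/N\big),$$

and $X$ is *$\varepsilon$-small* if $\|X\|\le\varepsilon$. Put $\varepsilon_0=8/r$. The *scales* are the numbers $2^i\varepsilon_0\le1/8$ with $i\ge0$. A $\tfrac18$-small side misses more than $3r/8$ rows, so it is proper.

For a seed $S$ and a scale $\varepsilon$, let **Find$(S,\varepsilon)$** repeat the procedure of Lemma 8(1) $\Theta(\Lambda)$ times with $p=\varepsilon r$ and $q=\varepsilon N$. It takes time $O(\varepsilon^2rN\Lambda^2)$. If an $\varepsilon$-small side contains $S$, whp it returns one.

### 7.1 Seeds

For a nonempty set $L$ consisting only of rows or only of columns, put

$$D(L)=L\cup\operatorname{supp}\sum_{u\in L}a_u.$$

We need two facts about nonempty sets $L$ of rows.

First, *every side $X$ contains $D(L)$ for some nonempty $L\subseteq X_R$.* This holds because the rows of $B[X_R,Y_C]$ are dependent by (2). In particular, every side has weight at least $1/r$.

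Second, *$D=D(L)$ has rank at least 3.* If $D$ misses at most one element, it spans $M$. Otherwise (2) gives $|D|\ge\operatorname{rk}D>\lambda(D)\ge\min(2,|D|)$, which implies the claim.

For $|L|\le2$, let $\sigma(L)$ consist of $L$ and the first $4-|L|$ elements of $D(L)\setminus L$, or all of them if there are fewer. It can be computed in $O(\Lambda)$ time using Next. It is a seed if $L$ consists of rows or if $|D(L)|\ge4$.

**Lemma 10.** *Let $\delta\le1/16$ be a scale. Suppose that $\delta=\varepsilon_0$ or that no side is $(\delta/2)$-small. In time $O(rN\Lambda^2)$ one can list $O(\delta^{-2}\Lambda)$ seeds such that, whp, every $\delta$-small side contains one of them.*

*Proof.* Repeat the following trial $\Theta(\delta^{-2}\Lambda)$ times.

- Choose rows $u,v$ independently and uniformly. List $\sigma(\{u\})$ and $\sigma(\{u,v\})$.
- Choose columns $u,v$ independently and uniformly. List $\sigma(\{u,v\})$ if it has four elements.

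If $\delta=\varepsilon_0$, also list all *special triples*. These are the sets $L$ of three rows such that either

- $\sum_{u\in L}a_u=0$, or
- $L$ is the neighbourhood of a column $y$, and $\sum_{u\in L}a_u=e_y$.

There are at most $r^2$ triples of the first kind, since the rows are distinct. They are found by sorting the row fingerprints and making one lookup for each pair of rows.

Triples of the second kind are found by scanning the columns. If $L,L'$ are of this kind, with columns $y,y'$, then $|L\cap L'|\equiv\sum_{u\in L}B[u,y']\pmod2$, which is 1 exactly when $y=y'$. So their incidence vectors are orthonormal over $\mathbb F_2$, and there are at most $r$ of them.

Since $\varepsilon_0^{-2}=r^2/64$, the bounds on the time and on the length of the list follow.

Next we count the inclusion-minimal $\delta$-small sides. Suppose two $\delta$-small sides $X,X'$ share three independent elements. Their union misses at least two elements, so $\lambda(X\cup X')\ge2$. By submodularity, $X\cap X'$ is a side. Hence a minimal $\delta$-small side is determined by any independent triple in it, and there are at most $N^3$ of them.

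It therefore suffices to show that a fixed $\delta$-small side $X$ either contains a listed special triple or receives a seed from one trial with probability $\Omega(\delta^2)$.

Put $\alpha=|X_R|\ge1$ and $\beta=|X_C|$. The *pattern* of $u\in X$ is the restriction of $a_u$ to $Y=V\setminus X$. The rows of $X$ have at most four patterns, and so do its columns.

*Case 1: $\alpha\ge\delta r/40$.* Call an ordered pair $(u,v)$ of rows of $X$ *good* if $u$ has pattern zero, or if $u\ne v$ and their patterns agree. Choosing a good pair gives a seed inside $X$.

If $\alpha\ge8$, there are at least $\alpha^2/4-\alpha\ge\alpha^2/8$ good pairs. So for any $\alpha$, if a good pair exists then there are at least $\alpha^2/64$. One is then chosen with probability $\Omega(\delta^2)$.

Suppose there is no good pair. Then the row patterns are distinct and nonzero, and they are dependent by (2). So $\alpha=3$, and the three patterns have rank 2 and sum to zero. Consequently $B[Y_R,X_C]=0$.

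The columns of $X$ are thus distinct vectors supported on $X_R$, each with at least two ones. Hence $|X|\le7$. So $X$ is $\varepsilon_0$-small, and the hypothesis forces $\delta=\varepsilon_0$. The sum of the three rows vanishes except at the column with neighbourhood $X_R$, if $X$ contains one. Therefore $X_R$ is a listed special triple.

*Case 2: $\alpha<\delta r/40$.* Then $\delta>\varepsilon_0$, so $X$ is not $(\delta/2)$-small. Hence $|X|>\delta N/2>20\alpha$. It follows that $\beta>19\alpha$ and $\beta>\delta N/4$.

At least $\beta^2/4$ ordered pairs $(u,v)$ of columns of $X$ have equal patterns. For these, $a_u+a_v$ is supported on $X_R$. Since the columns are distinct, this sum has at most one nonzero entry for at most $(\alpha+1)\beta<\beta^2/8$ pairs. Every other such pair gives a four-element seed inside $X$. One of them is chosen with probability at least $\beta^2/(8N^2)=\Omega(\delta^2)$. ∎

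### 7.2 Searching from a new triangle

Cutting off a side can make other sides small. We find them by searching from the new triangle $T$. Since $T$ and any further element form a seed, only one element has to be guessed.

Let $\mu$ be the distribution that picks a uniform row with probability $1/2$ and a uniform element otherwise.

For a scale $\delta\le1/16$, the procedure **Extend$(T,\delta)$** goes through the scales $\varepsilon=\varepsilon_0,2\varepsilon_0,\dots,2\delta$ in order. At each scale it calls Find$(T\cup\{u\},\varepsilon)$ for each candidate $u\notin T$, and it returns the first side found. The candidates are as follows.

- For $\varepsilon=\varepsilon_0$: all rows, and the elements of $\sigma(L)$ for each nonempty $L\subseteq T\cap R$. Note that $|T\cap R|\le2$.
- For $\varepsilon>\varepsilon_0$: $\Theta(\Lambda/\varepsilon)$ independent samples from $\mu$.

**Lemma 11.** *If a $2\delta$-small side contains $T$, then whp Extend returns such a side $X$ in time $O(\|X\|\,rN\Lambda^3)$. Otherwise it returns nothing, in time $O(\delta rN\Lambda^3)$.*

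*Proof.* The scales up to $\varepsilon$ together cost $O(\varepsilon rN\Lambda^3)$. This gives the second statement.

For the first, let $\varepsilon$ be the smallest scale at which some $\varepsilon$-small side $Z$ contains $T$. We show that whp some candidate lies in $Z\setminus T$.

If $\varepsilon=\varepsilon_0$, choose a nonempty $L\subseteq Z_R$ with $D(L)\subseteq Z$. Either $L$ contains a row outside $T$, or $L\subseteq T$ and the seed $\sigma(L)\subseteq Z$ has an element outside $T$.

If $\varepsilon>\varepsilon_0$, then $\|Z\|>\varepsilon/2$ and $\varepsilon N\ge\varepsilon r\ge16$. So $\|Z\setminus T\|\ge\varepsilon/4$ and $\mu(Z\setminus T)\ge\varepsilon/8$.

Thus whp a side $X$ is returned at scale $\varepsilon$. If $\varepsilon>\varepsilon_0$, minimality gives $\|X\|>\varepsilon/2$. Otherwise $\|X\|\ge1/r=\varepsilon/8$. ∎

### 7.3 A round

1. For each scale $\delta\le1/16$, in increasing order, run a *phase*. First compute the list of Lemma 10. Then, for each listed seed $S$ none of whose elements has been touched in this phase, do the following.
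   - Set $X\leftarrow$ Find$(S,\delta)$.
   - While a side $X$ has been returned, cut it off, let $T$ be its triangle, and set $X\leftarrow$ Extend$(T,\delta)$.
2. Repeat the following $\Theta(\Lambda)$ times. Draw six elements from $\mu$. If they are distinct, apply Lemma 8(2), with the first four as $S$ and the other two as $t,t'$. If the resulting side is proper, cut it off and end the round.
3. If the round has not ended, declare the current matroid a *leaf*.

The *children* of the round are the torsos that were cut off, together with the final current matroid unless it is a leaf. A nonempty execution of the while loop is called a *chain*.

**Lemma 12.** *Whp the following hold.*

1. *During a phase $\delta>\varepsilon_0$, no side is $(\delta/2)$-small at the start of the phase or after any completed chain.*
2. *At the end of phase $\delta$, no side is $\delta$-small.*

*Proof.* We first prove a claim about a completed chain.

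*Claim.* Every $\delta$-small side $Z$ after the chain contains a set $Z'$ that the chain did not touch and that was a side before the chain.

Let the chain cut off $X_1,\dots,X_s$, with triangles $T_1,\dots,T_s$. Then $T_i\subseteq X_{i+1}$ for $i<s$. By Lemma 11, no $2\delta$-small side of the final matroid contains $T_s$.

If $|Z\cap T_s|\ge2$, then $Z$ spans $T_s$, and $Z\cup T_s$ would be such a side. So $|Z\cap T_s|\le1$.

Put $Z'=Z\setminus T_s$. The complements of $Z$ and $Z'$ have the same span. Hence $\lambda(Z')\le2$, and $\operatorname{rk}Z'>\lambda(Z')$ by (2). Since $|Z'|\ge2$ and $Z'$ misses $T_s$, 3-connectivity gives $\lambda(Z')=2$. So $Z'$ is a side of the final matroid.

The set $Z'$ avoids $T_s$, so it was present before the last cut and avoids $X_s$. Hence it avoids $T_{s-1}$, and so on backwards. Thus $Z'$ is untouched. By Lemma 4(1), it was a side before the chain. This proves the claim.

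Untouched sets keep their weight. We now use induction over the phases. Part 1 holds at the start of a phase by part 2 for the previous phase, and the claim shows that each chain preserves it. In particular, the hypothesis of Lemma 10 holds.

For part 2, suppose a $\delta$-small side remains at the end of the phase. Apply the claim backwards through all chains of the phase. This gives a $\delta$-small side $Z_0$ of the phase's initial matroid that is never touched. By Lemma 4(1), it is a side throughout the phase.

By Lemma 10, $Z_0$ contains a listed seed $S$. When $S$ was processed, Find returned a side containing $S$, and cutting it off touched $S$. This is a contradiction. ∎

**Lemma 13.** *Whp a round takes time $O(rN\Lambda^4)$, a matroid declared a leaf has no proper side, and every child has rank at most $\frac{63}{64}r$ or at most $\frac{63}{64}N$ elements.*

*Proof. Running time.* In one phase, listing the seeds and running Find on them costs

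$$O(rN\Lambda^2)+O(\delta^{-2}\Lambda)\cdot O(\delta^2rN\Lambda^2)=O(rN\Lambda^3).$$

There are $O(\Lambda)$ phases. Step 2 costs $O(rN\Lambda^2)$.

It remains to bound the chains. By (3), each cut lowers the rank, so a round makes at most $r$ cuts. Each cut deletes its side and inserts at most three elements, of which at most two are rows. Summing over all sides cut off in the round,

$$\sum|X_R|\le3r,\qquad\sum|X|\le N+3r\le4N,\qquad\text{so}\qquad\sum\|X\|\le7.$$

By Lemmas 9 and 11, cutting off $X$ and the call to Extend that found it, if any, cost $O(\|X\|\,rN\Lambda^3)$.

The last, unsuccessful call to Extend in a chain costs $O(\delta rN\Lambda^3)$. Charge it to the first side $X_1$ of the chain. We have $\|X_1\|\ge\delta/8$. This follows from Lemma 12(1) if $\delta>\varepsilon_0$, and from $\|X_1\|\ge1/r$ otherwise. So all chains together cost $O(rN\Lambda^3)$.

*Leaves.* The last phase has $\delta>1/32$, so no side is $\frac1{32}$-small in Step 2. Suppose $X$ is a proper side, with complement $Y$. Both have weight greater than $1/32$. Since $N\ge r\ge256$, each has $\mu$-measure at least $1/128$, even after any three elements are removed.

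So with constant probability the six samples are distinct, $S\subseteq X$, and $t,t'\in Y$. Lemma 8(2) then returns a side contained in $X$, which is proper. Hence whp Step 2 makes a cut.

*Children.* A torso cut off in Step 1 has rank at most $r/8+2\le r/2$, by (1). If the round ends early, the current matroid has rank at most $r/2$.

For a cut in Step 2, each part has more than $r/32$ rows or more than $N/32$ elements. The torso of the opposite part then has rank at most $r-r/32+2\le\frac{63}{64}r$, or at most $N-N/32+3\le\frac{63}{64}N$ elements. ∎

### 7.4 Proof of Theorem 5

Run a round, output its leaf if there is one, and recurse on its children. All these matroids are 3-connected by Lemma 4. A 3-connected binary matroid of rank below 256 has bounded size, and we decompose it exhaustively in constant time.

Now let $r$ and $N$ refer to the original matroid. Neither rank nor size increases from a matroid to a child. By Lemma 13, their product falls by a factor of at least $64/63$. So the recursion has depth $O(\Lambda)$.

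By (3), the ranks $r_i\ge3$ at any one depth satisfy $\sum(r_i-2)\le r-2$, and hence $\sum r_i\le3r$. Each matroid has at most $N$ elements. Thus each depth costs $O(rN\Lambda^4)$, and the total is $O(rN\Lambda^5)$ whp. We abort if this time bound is exceeded.

Every cut is checked and performed by Lemma 9. So any output is a correct decomposition into torsos, whatever the random choices. By Lemma 13, whp no output matroid has a proper side. ∎

## 8. Remaining questions

Theorem 1 uses randomness, and its bound is near-linear in the number of entries rather than in the number of nonzero entries. We do not know whether the same bound can be achieved deterministically, or whether sparse matrices can be tested in time near-linear in their number of nonzeros.
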